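\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Katok conjecture in dimension three]
{An elementary proof of the Katok conjecture \\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent A smooth vector field $X$ on a closed manifold $M$ is \emph{cohomology free (CF)} if for every $f\in C^\infty(M)$ there is a constant $c$ for which the cohomological equation
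\begin{equation}\label{eq:CE}
Xu=f-c
\end{equation}
has a solution $u\in C^\infty(M)$. The model is a constant vector field $a$ on a torus $\R^d/\Z^d$ which is \emph{Diophantine}: for some $C,s>0$ one has $|k\cdot a|\geq C|k|^{-s}$ for all $k\in\Z^d\setminus\{0\}$. A.~Katok \cite{K} conjectured that every (CF) vector field is smoothly conjugate to such a model. An earlier conjecture of S.~Greenfield and N.~Wallach \cite{GW} on globally hypoelliptic vector fields is equivalent to it (see \cite[\S3]{F}). We give a short proof of the following theorem of G.~Forni \cite{F}.

\begin{theorem}\label{thm:main}
Let $X$ be a (CF) vector field on a closed, connected, orientable $3$-manifold $M$. Then one of the following holds:
\begin{enumerate}
\item $M$ is a torus and $X$ is smoothly conjugate to a Diophantine vector field;
\item $M$ is a rational homology sphere and $X$ is the Reeb field of a contact form.
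\end{enumerate}
The second alternative is incompatible with the Weinstein conjecture, according to which every Reeb flow has a periodic orbit.
\end{theorem}

Other proofs are due to A.~Kocsard \cite{Ko}, in part independently of \cite{F}, and to S.~Matsumoto \cite{M}. Forni relies on the fibration theorem of F. and J.~Rodriguez Hertz \cite{HH} and on the solution of the homogeneous case in \cite{GW}. Matsumoto's proof is the shortest we know. It quotes a periodic point theorem of Jiang, the classification of cohomology-free diffeomorphisms of the $2$-torus \cite{LS}, and the work of Flaminio and Forni on horocycle flows \cite{FF}. Like Forni, he reaches the homogeneous case by computing structure equations.

Our proof, in \S\S\ref{sec:CF}--\ref{sec:hom}, uses none of these results. We keep Forni's dichotomy between a contact form and an invariant plane field containing $X$, and his plan of showing that the flow is homogeneous in the latter case. Two observations then do the work. First, the vector fields killed by a power of $\ad X$ always form a Lie algebra, so there are no structure equations to compute. Second, one inequality for the norms $\|X^{-n}f\|$ excludes both Heisenberg nilflows and horocycle flows, without representation theory or invariant distributions. Only textbook facts are quoted, chiefly the Lefschetz fixed point theorem and the spectral theorem for elliptic operators.

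To deduce the Katok conjecture, all three earlier proofs invoke C.~Taubes's proof of the Weinstein conjecture \cite{T1}, which rests on Seiberg--Witten Floer homology. Forni asked for another way \cite[Problem~1]{F}. We provide one in \S\ref{sec:contact}, which is not needed for Theorem~\ref{thm:main}, through an elementary proof of the following statement.

\begin{theorem}\label{thm:contact}
A Reeb flow on a rational homology $3$-sphere is never uniquely ergodic.
\end{theorem}

Since (CF) flows are uniquely ergodic, the two theorems prove the Katok conjecture for closed orientable $3$-manifolds without gauge theory. Theorem~\ref{thm:contact} itself is due to Taubes \cite{T1}, \cite{T2}. To prove it we close an orbit by a perturbation and take the shortest periodic orbit of the new flow, of period $T$. This orbit bounds a surface of section, on which the Lefschetz theorem finds an orbit of period at most about $T/2$, a contradiction. We have not seen this descent elsewhere, but its ingredients have clear predecessors. Sections on the blow-up of an orbit go back to Fried \cite{Fr}. Their construction from positive linking is an idea of Ghys \cite{Gh}, and equidistributed Reeb orbits are used for this purpose in \cite{CDHR}. The quadratic growth of their genus was found by Dehornoy and Rechtman \cite{DR}. We prove all that we use.

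\section{Cohomology-free vector fields}\label{sec:CF}

\noindent From now on $M$ is a closed, connected, orientable $3$-manifold and all objects are smooth. Vector fields and forms are real. Functions may be complex, which does not affect the (CF) property. The next lemma collects standard facts from \cite{K} and \cite{HH}.

\begin{lemma}\label{lem:basic}
Let $X$ be a (CF) vector field on $M$.
\begin{enumerate}
\item The flow preserves a volume form $\omega$, and it is uniquely ergodic and minimal.
\item If $X^kf=0$ for some $k\geq1$, then $f$ is constant. The operator $X$ is a bijection of the space $C^\infty_0(M)$ of functions of zero $\omega$-average.
\item Every $1$-form differs by an exact form from a form $\theta$ with $\theta(X)$ constant. Such a form satisfies $\Lie_X\theta=\imath_Xd\theta$.
\item If $\theta\neq0$ is a closed $1$-form with integer periods, then $\theta(X)\not\equiv0$.
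\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a volume form $w$, write $\Lie_Xw=fw$ and solve \eqref{eq:CE}. Then $\omega=e^{-u}w$ satisfies $\Lie_X\omega=c\,\omega$, and $c=0$ by Stokes' theorem. For any $f$, the constant in \eqref{eq:CE} is the integral of $f$ against every invariant probability measure, so there is only one such measure. It has full support, hence the flow is minimal.

(2) If $Xf$ is constant, then $Xf=0$ by integration, and $f$ is constant by minimality. Both claims follow, the first by induction.

(3) Given $\theta_0$, solve \eqref{eq:CE} for $f=\theta_0(X)$ and let $\theta=\theta_0-du$. The last assertion is Cartan's formula.

(4) Otherwise $\exp(2\pi i\int\theta)$ would be a non-constant invariant function.
\end{proof}

\section{The first Betti number}\label{sec:Betti}

\noindent We write $\beta_1$ for the first Betti number. The following lemma is a quantitative form of a classical argument (compare Fuller \cite{Fu} and \cite[\S5.2]{F}). Theorem~\ref{thm:main} needs it only for flows without periodic orbits. The factor $1/2$ is what will matter in \S\ref{sec:contact}.

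\begin{lemma}\label{lem:Lef}
Let $N$ be a compact, connected, orientable $3$-manifold and $W$ a vector field tangent to its (possibly empty) boundary. Let $\theta$ be a closed $1$-form with $\theta(W)>0$ and with group of periods $\Z$, and let $S$ be a fiber of a map $p:N\to\R/\Z$ with $dp=\theta$. If
$$
\int_\gamma\theta>\tfrac12\beta_1(S)+2\qquad\text{for every periodic orbit $\gamma$ of $W$,}
$$
then $\beta_1(N)\geq2$.
\end{lemma}

\begin{proof}
The manifold $N$ is the mapping torus of the return map $F:S\to S$, which preserves orientation, and $S$ is connected because the group of periods is $\Z$. Let $A$ be the action of $F$ on $H_1(S,\R)$. Since $\beta_1(N)=1+\dim\ker(1-A)$, we must show that $\Delta(t)=\det(1-tA)$ vanishes at $t=1$.

Let $b=\beta_1(S)$ and $\ell=\lfloor b/2\rfloor+2$. For $0<|k|\leq\ell$ the map $F^k$ has no fixed point. By the Lefschetz theorem $\tr A^k=e$, where $e=2$ if $S$ is closed and $e=1$ otherwise. The identity $\Delta(t)=\exp(-\sum_{k\geq1}t^k\tr A^k/k)$ shows that $\Delta(t)\equiv(1-t)^e$ modulo $t^{\ell+1}$. If $b\leq4$, then $b\leq\ell$ and we are done. The same congruence holds for $\det(1-tA^{-1})$, whose coefficients are, up to a non-zero factor, those of $\Delta$ in reverse order. So if $b\geq5$, the first $\lfloor b/2\rfloor+1$ coefficients of $\Delta$ add up to zero, and so do the remaining $\lceil b/2\rceil$.
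\end{proof}

\noindent We can now state the dichotomy, which for $\beta_1(M)=0$ is Forni's.

\begin{proposition}\label{prop:dich}
Let $X$ be a (CF) vector field on $M$. Then $\beta_1(M)\neq1$. Moreover, either alternative \textup{(2)} of Theorem~\ref{thm:main} holds, or there is a nowhere vanishing $1$-form $\alpha$ with
\begin{equation}\label{eq:alpha}
\Lie_X\alpha=0,\qquad\alpha(X)=0.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\beta_1(M)\geq1$. By Lemma~\ref{lem:basic}(3),(4), there is a closed form $\theta$ with group of periods $\Z$ such that $\theta(X)$ is a positive constant. As there are no periodic orbits, Lemma~\ref{lem:Lef} gives $\beta_1(M)\geq2$. Hence there are two linearly independent closed forms which are constant on $X$, and a non-zero combination $\alpha$ of them satisfies \eqref{eq:alpha}.

Suppose that $\beta_1(M)=0$. Then $H^2(M,\R)=0$, so $\imath_X\omega=d\alpha$, and we may take $\alpha(X)$ to be a constant $c$. If $c\neq0$, then $\alpha\wedge d\alpha=c\,\omega$ and $X$ is the Reeb field of the contact form $\alpha/c$. If $c=0$, then $\alpha$ is a non-zero solution of \eqref{eq:alpha}.

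Finally, by minimality a non-zero invariant form vanishes nowhere.
\end{proof}

\section{The homogeneous case}\label{sec:hom}

\noindent In this section $X$ is (CF) and $\alpha$ is a nowhere vanishing solution of \eqref{eq:alpha}. Let $\g$ be the space of vector fields on $M$ which are killed by some power of $\ad X=[X,\cdot\,]$. Since $\ad X$ is a derivation, $\g$ is a Lie algebra by the Leibniz rule.

\begin{proposition}\label{prop:Lie}
The Lie algebra $\g$ has a basis which is a frame of $TM$. Every $W\in\g$ preserves $\omega$ and satisfies $\tr(\ad W|_\g)=0$. Moreover $\dim\g/[\g,\g]=\beta_1(M)$.
\end{proposition}

\begin{proof}
Choose vector fields $Y,Z$ with $\imath_Y\imath_X\omega=\alpha$ and $\alpha(Z)=1$. Then $X,Y$ span $\ker\alpha$ and $X,Y,Z$ is a frame. Since $\omega$ and $\alpha$ are invariant,
$$
[X,Y]=aX,\qquad[X,Z]=bY+cX
$$
for some functions $a,b,c$. Replacing $Y$ by $Y-uX$ changes $a$ into $a-Xu$, so we can make $a$ constant. In the same way we make $b$ constant by subtracting from $Z$ a multiple of $Y$, and then $c$ by subtracting a multiple of $X$. Now $X,Y,Z\in\g$. Conversely, let $W=f_1X+f_2Y+f_3Z\in\g$. The $Z$-component of $(\ad X)^kW$ is $X^kf_3$, so $f_3$ is constant by Lemma~\ref{lem:basic}(2). Subtracting $f_3Z$, we find likewise that $f_2$, and then $f_1$, is constant. Thus $X,Y,Z$ is a basis of $\g$.

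The volume form $\nu$ with $\nu(X,Y,Z)=1$ satisfies $\Lie_W\nu=-\tr(\ad W|_\g)\,\nu$ for $W\in\g$, so the trace vanishes by Stokes' theorem. Being $X$-invariant, $\nu$ is a constant multiple of $\omega$.

Regard the elements of $\g^*$ as $1$-forms on $M$. Such a form is closed if and only if it vanishes on $[\g,\g]$. If it is non-zero, it has no zeros and so is not exact. On the other hand, by Lemma~\ref{lem:basic}(3) each class in $H^1(M,\R)$ contains an invariant form $\theta$. For $W\in\g$ and $k$ large, $X^k(\theta(W))=\theta((\ad X)^kW)=0$, so $\theta(W)$ is constant and $\theta\in\g^*$. Hence $H^1(M,\R)\cong(\g/[\g,\g])^*$.
\end{proof}

\noindent The next lemma will force $\g$ to be abelian. It is an operator version of the fact that a non-zero solution of an ordinary differential equation cannot be flat at a regular singular point, a principle familiar from the asymptotics of matrix coefficients \cite{CM}.

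\begin{lemma}\label{lem:op}
Let $X$ and $H$ be skew-symmetric operators on a complex inner product space $V$, with $X$ bijective and $[H,X]=X$. Let $P,Q$ be polynomials with $\deg Q\geq1$. If $f\in V$ and $Q(H)f=P(X)f$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose that $f\neq0$ and let $u_n=X^{-n}f$ for $n\in\Z$. Since $X^{-1}H=(H+1)X^{-1}$,
$$
Q(H+n)\,u_n=P(X)\,u_n .
$$
We have $\|u_n\|^2=|\langle u_{n-1},u_{n+1}\rangle|\leq\|u_{n-1}\|\,\|u_{n+1}\|$, so the ratio $\|u_{n-1}\|/\|u_n\|$ is non-increasing in $n$. As $X^ju_n=u_{n-j}$, it follows that $\|P(X)u_n\|/\|u_n\|$ stays bounded as $n\to+\infty$. But $\|(H+z)u\|\geq|\mathrm{Re}\,z|\,\|u\|$ for all $z\in\C$ and $u\in V$, by skew-symmetry. Factoring $Q$, we get $\|Q(H+n)u_n\|/\|u_n\|\to\infty$, a contradiction.
\end{proof}

\noindent We use the inner product of $L^2(M,\omega)$, for which the elements of $\g$ are skew-symmetric. The sum of the squares of a basis of $\g$ is a symmetric elliptic operator. Its eigenspaces are therefore finite-dimensional, consist of smooth functions and span a dense subspace of $C^\infty(M)$. By Propositions~\ref{prop:dich} and~\ref{prop:Lie} there are three cases.

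\subsection{$\beta_1(M)=3$}
Here $\g$ is abelian and generates an action of $\R^3$ with open orbits. So $M$ is the quotient of $\R^3$ by a lattice, which we may take to be $\Z^3$, and $X$ is a constant vector field $a$. By the open mapping theorem, $\|u\|_{C^0}\leq C\|Xu\|_{C^s}$ on $C_0^\infty(M)$ for some $C,s$. For $u=e^{2\pi ik\cdot x}$ this gives $1\leq C'|k\cdot a|\,|k|^s$, so $a$ is Diophantine.

\subsection{$\beta_1(M)=2$}
Here $[\g,\g]$ is a line $\R Y$. It is central, since $[W,Y]=\tr(\ad W|_\g)\,Y=0$ for $W\in\g$. By Lemma~\ref{lem:basic}(4) some closed form in $\g^*$ is non-zero on $X$, so $X\notin\R Y$. The bracket is a non-zero alternating form on the plane $\g/\R Y$, so there is a basis $X,Y,Z$ with $[X,Z]=Y$.

The operator $Y\neq0$ commutes with $L=X^2+Y^2+Z^2$. Hence there is $f\neq0$ with $Lf=\mu f$ and $Yf=i\lambda f$, where $\lambda\in\R\setminus\{0\}$. The space $V=\ker(Y-i\lambda)\subset C_0^\infty(M)$ is preserved by $X$, $X^{-1}$ and $Z$. On it $[X,Z]=i\lambda$, so $H=\frac i\lambda XZ+\frac12$ is skew-symmetric and $[H,X]=X$. Since $X^2Z^2=XZ(XZ+i\lambda)$,
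$$
-\lambda^2\big(H-\tfrac12\big)\big(H-\tfrac32\big)f=X^2Z^2f=X^2(\mu+\lambda^2-X^2)f .
$$
This contradicts Lemma~\ref{lem:op}.

\subsection{$\beta_1(M)=0$}
Here $\g=[\g,\g]$ has dimension $3$, so it is $\mathfrak{so}(3)$ or $\mathfrak{sl}(2,\R)$. Since $X\neq0$ is nilpotent, it is the latter, and there is a basis $X,H,Z$ with
$$
[H,X]=X,\qquad[H,Z]=-Z,\qquad[X,Z]=2H .
$$
By these relations $X-Z$ commutes with $L=H^2+\frac12(X^2+Z^2)$. Hence there is a non-zero $f\in V=C_0^\infty(M)$ with $Lf=\mu f$ and $(X-Z)f=\kappa f$. Then $Z^2f=Z(X-\kappa)f=(X-\kappa)^2f-2Hf$, so that
$$
(H^2-H)f=\big(\mu-\tfrac12X^2-\tfrac12(X-\kappa)^2\big)f .
$$
This again contradicts Lemma~\ref{lem:op}.

\smallskip
\noindent Thus \eqref{eq:alpha} implies alternative (1). Together with Proposition~\ref{prop:dich} this proves Theorem~\ref{thm:main}; its last assertion holds because a minimal flow on $M$ has no periodic orbit. \qed

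\section{The contact case}\label{sec:contact}

\noindent We now prove Theorem~\ref{thm:contact}, using only Lemma~\ref{lem:Lef} from the previous sections. Let $X$ be the Reeb field of a contact form $\alpha$ on a rational homology sphere $M$, and suppose that its flow is uniquely ergodic. Orient $M$ by $\omega=\alpha\wedge d\alpha$ and $\xi=\ker\alpha$ by $d\alpha$, and scale $\alpha$ so that $\int_M\omega=1$. Fix a Riemannian metric, and a non-increasing function $\psi$ on $[0,\infty)$, equal to $1$ on $[0,4/5]$ and supported in $[0,1)$. We write $\psi_r(z)=\psi(|z|/r)$.

\subsection{Closing an orbit}
We need a perturbation which is bounded, but not necessarily small, in the $C^1$ norm. This makes closing easy.

\begin{lemma}\label{lem:close}
There are vector fields $X_n$, bounded in $C^1$ and converging uniformly to $X$, each of which has a periodic orbit.
\end{lemma}

\begin{proof}
Take a flow box $D\times[0,\delta]$ with coordinates $(z,t)$, in which $X=\partial_t$. Let $D_\varepsilon\subset D\times\{0\}$ be the disc $|z|<\varepsilon$. The first return map to $D_\varepsilon$ is defined almost everywhere, is injective and preserves the area $d\alpha$. For small $\varepsilon$ the disc $D_{4\varepsilon/5}$ carries more than half of the area of $D_\varepsilon$, so it contains a point $x$ together with its first return $y$. Take $h\geq0$ supported in $(0,\delta)$ with $\int h=1$. Add to $X$ the horizontal field $h(t)\psi_\varepsilon(z)(x-y)$, which is $O(\varepsilon)$ and has derivative $O(1)$. The new orbit of $(y,0)$ reaches $(x,\delta)$. It then follows the old orbit back to $(y,0)$, without meeting the support of the perturbation. Now let $\varepsilon=1/n$.
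\end{proof}

\noindent For large $n$ the field $X_n$ has no zeros, so it has a periodic orbit $K=K_n$ whose period $T=T_n$ is \emph{the least among all its periodic orbits}. Let $\mu_n$ be the invariant probability measure on $K$. Every weak limit of the $\mu_n$ is $X$-invariant, so $\mu_n\to\omega$. In particular $T\to\infty$. Below, $n$ is large, constants $C$ and bounds $O(\cdot)$ are uniform in $n$, and $o(\cdot)$ refers to $n\to\infty$.

\subsection{A closed form on the complement}
Since $H^2(M,\R)=0$, the curvature form of a metric connection on $\xi$ is exact, and subtracting a primitive makes the connection flat. Hence there is a closed $1$-form $\Theta$ on the complement of the zero section of $\xi$ which equals $d\vartheta/2\pi$ in the fiber coordinate $z=\rho e^{i\vartheta}$ of any local parallel, positive, orthonormal frame.

Let $U_r=\{v\in\xi|_K:|v|<r\}$ and let $\Phi:U_r\to M$ be the exponential map. We use local coordinates $(t,z)$ on $U_r$, where $t\in\R/T\Z$ is the time along $K$. The $X_n$ are bounded in $C^1$ and uniformly transverse to $\xi$. By the inverse function theorem there is therefore $r_0>0$, independent of $n$, such that $\Phi$ is an orientation preserving embedding on each piece $\{|t-t_0|<r_0,\ |z|<r_0\}$, with $D\Phi$, $(D\Phi)^{-1}$ and $D^2\Phi$ uniformly bounded. The field $\Phi^*X_n$ is then uniformly Lipschitz and equals $\partial_t$ on $\{z=0\}$. So it is $\partial_t+O(|z|)$, and
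\begin{equation}\label{eq:twist}
|\Theta(\Phi^*X_n)|\leq C .
\end{equation}
A sufficiently thin tube, depending on $n$, is embedded by $\Phi$. Through it we also regard $\Theta$ as a form on a punctured neighborhood of $K$ in $M$.

\begin{lemma}\label{lem:eta}
There is a closed $1$-form $\eta$ on $M\setminus K$ such that $\eta-\Theta$ extends smoothly across $K$ and, uniformly on $M\setminus K$,
\begin{equation}\label{eq:eta}
\eta(X_n)=(1+o(1))\,T .
\end{equation}
\end{lemma}

\begin{proof}
We first choose radii $r=r_n\to0$ such that
\begin{equation}\label{eq:count}
\text{each $x\in M$ has at most $Cr^2T$ preimages in $U_r$.}
\end{equation}
Let $r<r_0$. The $t$-coordinates of distinct preimages of $x$ are at least $r_0$ apart. After each of them, $K$ stays for a time $r$ in the ball $B(x,C_0r)$, where $C_0=1+\sup_n\|X_n\|_{C^0}$. So there are at most $(T/r)\,\mu_n(B(x,C_0r))$ preimages. For fixed $r$, a finite cover of $M$ by balls and the convergence $\mu_n\to\omega$ give $\sup_x\mu_n(B(x,C_0r))\leq Cr^3$ for all large $n$, with $C$ independent of $r$. Thus \eqref{eq:count} holds if $r_n\to0$ slowly enough.

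Let $\Phi_*$ denote the push-forward of forms by the local diffeomorphism $\Phi$, that is, the sum over preimages, and set
$$
\sigma=\Phi_*(\psi_r\Theta),\qquad\tau=\Phi_*(-d\psi_r\wedge\Theta).
$$
Then $\tau$ is a smooth closed $2$-form on $M$, and $\sigma$ is smooth on $M\setminus K$ with $d\sigma=-\tau$. Also $\sigma-\Theta$ extends smoothly across $K$: if $r'<r$ is so small that $U_{r'}$ is embedded, then $(\psi_r-\psi_{r'})\Theta$ is smooth and compactly supported in $U_r$, so its push-forward is smooth on $M$. From \eqref{eq:twist}, \eqref{eq:count} and $|d\psi_r\wedge\Theta|\leq Cr^{-2}$ we obtain
$$
|\sigma(X_n)|\leq Cr^2T=o(T),\qquad|\tau|\leq CT .
$$

The form $-d\psi_r\wedge\Theta$ involves only $z$, and it is non-negative with integral $1$ on each fiber. So for every $1$-form $\zeta$ on $M$,
$$
\frac1T\int_M\tau\wedge\zeta=\int_M\zeta(X_n)\,d\mu_n+O(r)\ \longrightarrow\ \int_M\zeta(X)\,\omega=\int_Md\alpha\wedge\zeta .
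$$
Being uniformly bounded, the closed forms $\tau/T-d\alpha$ thus tend to $0$ weakly in $L^4$. Let $G$ be the inverse of the Hodge Laplacian on $2$-forms, which exists since $H^2(M,\R)=0$. The operator $d^*G$ sends closed forms to primitives. It is bounded from $L^4$ to $W^{1,4}$, hence compact from $L^4$ to $C^0$. Therefore $\lambda=d^*G(\tau-T\,d\alpha)$ is a smooth primitive of $\tau-T\,d\alpha$ with $\|\lambda\|_{C^0}=o(T)$. Since $\alpha(X_n)\to1$ uniformly, the form $\eta=\sigma+T\alpha+\lambda$ has the required properties.
\end{proof}

\subsection{The surface of section}
Let $\pi:N\to M$ be the blow-up of $K$, obtained by allowing $\rho=0$ in the polar coordinates $(t,\rho,\vartheta)$ around $K$. Its boundary $\partial N$ is the unit circle bundle of $\xi|_K$. Since $X_n$ is tangent to $K$, it lifts to a smooth vector field $W$ on $N$, tangent to $\partial N$. The forms $\eta$ and $\Theta$ extend smoothly to $\partial N$, where \eqref{eq:twist} and \eqref{eq:eta} persist by continuity. The restriction of $\eta-\Theta$ to $\partial N$ is the pull-back of a form on $K$. Evaluating it on $W$, we find
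\begin{equation}\label{eq:bdry}
(\eta-\Theta)|_{\partial N}=g(t)\,dt,\qquad g=(1+o(1))\,T .
\end{equation}

As $M$ is a rational homology sphere, $H_1(N,\Q)$ is one-dimensional and generated by a meridian, that is, a fiber of $\partial N\to K$. The period of $\eta$ on a meridian is $1$, so its group of periods is $\frac1m\Z$ for some integer $m=m_n\geq1$. Write $m\eta=dp$ with $p:N\to\R/\Z$, and let $S$ be a fiber of $p$. It is a connected surface with boundary, transverse to $W$.

\begin{lemma}\label{lem:genus}
We have $\beta_1(S)\leq(1+o(1))\,mT^2$.
\end{lemma}

\begin{proof}
Along $\partial S$, project $\partial_\rho$ to $TS$ parallel to $W$. The result points into $S$; extend it to a vector field $v$ on $S$ with isolated zeros. Projecting $\pi_*v$ to $\xi$ parallel to $X_n$ gives a section $s$ of $\pi^*\xi$ over $S$. Over the interior of $S$ the map $v\mapsto s$ is a bundle isomorphism. At a point of $\partial S$, the value of $s$ is that same point, seen as a unit vector of $\xi$. By the Poincar\'e--Hopf theorem for $v$, and Stokes' theorem for the closed form $s^*\Theta$ away from the zeros,
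$$
\chi(S)=\pm\int_{\partial S}s^*\Theta=\pm\int_{\partial S}\Theta .
$$
Since $p$ has degree $m$ on a meridian, the projection $\partial S\to K$ has degree $\pm m$. Since $\eta$ vanishes on $TS$, formula \eqref{eq:bdry} gives $|\chi(S)|=m\int_0^Tg\,dt=(1+o(1))\,mT^2$. Finally $\beta_1(S)=1-\chi(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Every periodic orbit $\gamma$ of $W$, including those in $\partial N$, covers a periodic orbit of $X_n$. By the choice of $K$ its period is at least $T$. By \eqref{eq:eta} and Lemma~\ref{lem:genus}, for large $n$ all such orbits satisfy
$$
\int_\gamma m\eta\geq(1-o(1))\,mT^2>\tfrac12\beta_1(S)+2 .
$$
Lemma~\ref{lem:Lef} gives $\beta_1(N)\geq2$, whereas $\beta_1(N)=1$.
\end{proof}

\section{A question}

\noindent Lemma~\ref{lem:op} does not depend on the dimension of $M$. The argument of \S\ref{sec:contact} does, since it needs a periodic orbit to have codimension $2$. This suggests the following test case for the Katok conjecture.

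\begin{problem}
Show that no Reeb vector field on a closed contact $5$-manifold is (CF).
\end{problem}

\end{document}
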